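\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\nS}{\nabla_{\Sp}}
\newcommand{\dS}{\operatorname{div}_{\Sp}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{On the continuum limit of a random abrasion model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the collision model of abrasion in which a convex body loses, at each step, a cap of small volume in a uniformly random direction. We prove that in every dimension, and from every convex initial body, the process converges at a polynomial rate to Firey's Gauss curvature flow. For smooth initial bodies, the fluctuations are Gaussian and are governed by the linearised flow driven by white noise. In three dimensions and with equal chips, every body becomes round and stays round until only a bounded number of chips is left, and its late fluctuations form a universal log-correlated Gaussian field on the sphere.
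\end{abstract}

\section{Introduction}

\subsection{Motivation}

The wear of a stone under many weak collisions has two standard descriptions. The first is a partial differential equation. Firey \cite{Firey} argued that a convex stone which hits a plane from uniformly random directions should recede with speed proportional to its Gauss curvature, and Bloore \cite{Bloore} extended the equation to abraders of finite size. Firey's equation is by now well understood. Smooth solutions shrink to a point \cite{Tso} and become spherical as they do so, by Andrews \cite{Andrews} in $\R^3$ and by Guan and Ni \cite{GN} and Brendle, Choi and Daskalopoulos \cite{BCD} in higher dimensions.

The second description follows the collisions one by one. In the chopping model of Domokos, Sipos and V\'arkonyi \cite{DSV}, each collision removes a prescribed small volume by a planar cut. When the abrader is large, the normal of the cut is uniformly distributed on the sphere. Domokos, Jerolmack, Sipos and T\"or\"ok \cite{DJST} found that this version of the model agrees closely both with Firey's equation and with laboratory experiments. Krapivsky and Redner \cite{KR} studied a planar corner-cutting model. B\'ar\'any, Domokos and Szesztay \cite{BDS} analysed a three-dimensional one, in which the chips shrink together with the edges and the edge net tends to a fractal. They point out that the agreement between the collision models and the equations has not been supported by any theorem. Our aim is to prove such a theorem for large abraders, and to determine what the equation leaves out.

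The closest rigorous results that we know concern other processes. Ishii and Mikami \cite{IM1,IM2} constructed random approximation schemes for the Gauss curvature flow, and Ushijima and Yagisita \cite{UY} constructed a deterministic one. In these schemes the allowed moves are fixed in advance, and their rates are prescribed through a discretised curvature. Calder and Smart \cite{CS} proved that the convex hull peeling of a random point cloud converges to a flow by a power of the Gauss curvature; they left the fluctuations of that process as an open problem.

Our first result (Theorem~\ref{thm:limit}) states that random chipping with chips of mean volume $\eps$ converges to Firey's flow as $\eps\to0$, for every convex initial body. Our main result (Theorem~\ref{thm:clt}) is a central limit theorem about this limit: to leading order, the random part of the shape is an explicit linear function of the collisions. The last result (Theorem~\ref{thm:final}) describes the end of the process in $\R^3$. It contains the analogue of Firey's conjecture for the collision model itself, and it identifies the late fluctuations with a close relative of the Gaussian free field.

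Theorem~\ref{thm:limit} rests on an $L^1$ contraction of Crandall--Tartar type \cite{CT} and on doubling of variables, as used by Kuznetsov \cite{Kuz} for numerical schemes and by Rezakhanlou \cite{Rez} for particle systems. Theorem~\ref{thm:clt} is harder. On the scale of one chip the body is a rough random polyhedron, for which we know no invariant measure and no mixing estimate. We follow an infinitesimal piece of missing material as later chips move it around. This is the analogue of a second class particle \cite{FF}, and the reduction of a fluctuation problem to the homogenisation of a random walk goes back to Naddaf and Spencer \cite{NS}. The new point is that the walk can be homogenised with no information on the local statistics of the polyhedron. By a classical theorem of Dupin on floating bodies, its mean jump is an exact gradient with respect to the direction of the collision. An integration by parts on the sphere then produces the linearised flow, and the error is controlled by entropy dissipation, in the spirit of \cite{GPV}.

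We do not treat the edge and face events of the chopping model, which correspond to the other terms of Bloore's equation. Nor do we identify the fluctuations during the initial period in which a polyhedron still has flat sides \cite{Ham}.

Section~\ref{sec:model} defines the model and states the three theorems. They are proved in Sections~\ref{sec:limit}, \ref{sec:clt} and~\ref{sec:final}, respectively.

\section{The model, the flow, and the main results}\label{sec:model}

\subsection{The random chipping model}

Let $d\ge2$. A \emph{convex body} is a compact convex subset of $\R^d$ with non-empty interior. We write $|K|$ for its volume, $h_K$ for its support function, and $d_H$ for the Hausdorff metric. Let $\Sp$ be the unit sphere, $\omega$ its surface area and $\sigma$ the uniform probability measure on it. For $\sigma$-almost every $u$ there is exactly one point $y_K(u)\in K$ with $y_K(u)\cdot u=h_K(u)$. The integral of a function $f$ against a measure $\phi$ is denoted by $\phi(f)$.

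\begin{definition}[chipping]
Let $K$ be a convex body, $u\in\Sp$ and $0<v<|K|$. Let $a=a_K(u,v)$ be the number for which the \emph{chip} $Q_K(u,v)=K\cap\{x\cdot u\ge a\}$ has volume $v$. The \emph{new face} and the \emph{chipped body} are
$$
F_K(u,v)=K\cap\{x\cdot u=a\},\qquad \cC_{u,v}(K)=K\cap\{x\cdot u\le a\}.
$$
We put $\cC_{u,0}(K)=K$. If $v\ge|K|$, in particular if $K$ is empty, then we put $a=-\infty$, so that the chipped body is empty.
\end{definition}

Let $u_1,\xi_1,u_2,\xi_2,\ldots$ be independent. The $u_n$ have law $\sigma$, and the $\xi_n$ have a common law on a bounded interval $(0,b]$, with $\E\xi_n=1$. Given a convex body $K_0$ and $\eps>0$, the \emph{random chipping sequence} is
$$
K_n=\cC_{u_n,v_n}(K_{n-1}),\qquad v_n=\eps\xi_n .
$$
Let $\cF_n$ be the $\sigma$-algebra generated by the first $n$ collisions. If $K_0$ is a polyhedron, then so is every $K_n$, and each vertex is hit with probability proportional to its exterior solid angle. This is the vertex event of \cite{DSV,DJST}, with a bounded chip distribution that does not change in time. In contrast with \cite{BDS}, a chip may contain several vertices.

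\begin{lemma}\label{lem:basic}
Let $K,K'$ be convex bodies, and write $\cC=\cC_{u,v}$.
\begin{enumerate}
\item[(i)] If $K\subset K'$, then $\cC(K)\subset\cC(K')$. In general, $|\cC(K)\triangle\cC(K')|\le|K\triangle K'|$. Both statements also hold if one of the sets is empty.
\item[(ii)] If $\diam(K\cup K')\le\rho$ and $0<v<|K|$, then
$$
h_K(u)-a_K(u,v)\le\rho\Big(\frac v{|K|}\Big)^{1/d},\qquad
d_H(K,K')\le\rho\Big(\frac{|K\triangle K'|}{\min\{|K|,|K'|\}}\Big)^{1/d}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,a'$ be the levels of the two cuts. If $K\subset K'$, then $a\le a'$, which gives the inclusion. For the inequality, we may assume by symmetry that $a\le a'$. If $\cC(K)$ is empty, then $|\cC(K')|=(|K'|-v)_+\le|K\triangle K'|$. Otherwise $\cC(K)\setminus\cC(K')\subset K\setminus K'$ and $|\cC(K')|-|\cC(K)|=|K'|-|K|$. Now use the identity $|A\triangle A'|=2|A\setminus A'|+|A'|-|A|$.

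For $x\in K$ and $0<r\le\rho$, the set $x+(r/\rho)(K-x)$ lies in $K$, is within distance $r$ of $x$, and has volume $(r/\rho)^d|K|$. For the first bound in (ii), take $x\cdot u=h_K(u)$ and $r=h_K(u)-a$. For the second, take $r=\operatorname{dist}(x,K')$, and then exchange $K$ and $K'$.
\end{proof}

\subsection{The limit shape}

We measure time by the volume lost.

\begin{definition}[Gauss curvature flow]
A decreasing family $(L_t)_{0\le t<|L_0|}$ of convex bodies is a \emph{Gauss curvature flow} if, for every $t$ and every continuous function $f$,
\begin{equation}\label{eq:flow}
\int_{L_t}f\,dx=\int_{L_0}f\,dx-\int_0^t\int_\Sp f(y_{L_s}(u))\,d\sigma(u)\,ds.
\end{equation}
\end{definition}

In particular, $|L_t|=|L_0|-t$. We call a convex body \emph{smooth} if its boundary is $C^\infty$ and has positive principal curvatures. If $L_0$ is smooth, then by \cite{Tso} (see \cite{GH} for $d=2$) there is a family of smooth bodies $L_t$, depending smoothly on $t\in[0,|L_0|)$, whose boundaries move inwards with speed $\kappa/\omega$. Here $\kappa$ is the Gauss curvature. Changing variables by the Gauss map gives \eqref{eq:flow}.

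For a general $L_0$, take smooth bodies $L_0^j$ decreasing to $L_0$. By the comparison principle, the $L_t^j$ decrease to a body $L_t$ of volume $|L_0|-t$. We have $y_{L_t^j}(u)\to y_{L_t}(u)$ whenever the latter point is defined, so \eqref{eq:flow} passes to the limit. Up to the factor $\omega$ in time, this is the usual viscosity solution, as in \cite{Andrews}. Thus a flow exists from every convex body.

\begin{theorem}\label{thm:limit}
Let $K_0\subset\R^d$ be a convex body, let $(L_t)$ be a Gauss curvature flow with $L_0=K_0$, and let $0<T<|K_0|$. There is $C>0$ such that for every $0<\eps<1$
$$
\Pb\Big(\max_{n\le T/\eps}|K_n\triangle L_{n\eps}|>C\eps^{1/(2d)}\Big)\le C\exp\big(-\eps^{-1/2}/C\big).
$$
The constant depends only on $d$, $b$, an upper bound for $\diam K_0$, and a positive lower bound for $|K_0|-T$.
\end{theorem}

By Lemma~\ref{lem:basic}(ii), the convergence also holds in the Hausdorff metric. If we apply the same chips to two initial bodies and let $\eps\to0$, we see that any two flows satisfy
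\begin{equation}\label{eq:flowcontr}
|L_t\triangle L_t'|\le|L_0\triangle L_0'|.
\end{equation}
In particular, the flow is determined by its initial body.

\subsection{The fluctuations}

Suppose that $L_t$ is smooth. Let $H_t=h_{L_t}$, viewed as a $1$-homogeneous function on $\R^d$, and let $y_t=y_{L_t}=\nabla H_t$. Let $R_t(u)$ be the restriction of the Hessian of $H_t$ to $u^\perp$. Its eigenvalues are the principal radii of curvature. Put
$$
k_t=-\partial_tH_t=\frac1{\omega\det R_t},\qquad A_t=k_tR_t^{-1}.
$$
Given $f\in C^\infty(\R^d)$ and a time $T$, let $g=g^{f,T}$ be the smooth solution of the backward parabolic problem on the sphere
\begin{equation}\label{eq:back}
\partial_tg_t+\dS(A_t\nS g_t)=0\quad(t\le T),\qquad g_T=f\circ y_T .
\end{equation}
Note that $\sigma(g_t)$ does not depend on $t$. Throughout, $\gamma=1/(7d^2)$.

\begin{theorem}\label{thm:clt}
Let $K_0\subset\R^d$ be a smooth convex body, $0<T<|K_0|$ and $f\in C^\infty(\R^d)$. Put $N=\lfloor T/\eps\rfloor$ and $I=I^{f,T}=\int_{K_N}f\,dx$. There is $C>0$ such that for every $0<\eps<1$
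\begin{equation}\label{eq:linear}
\Big\|I-\E I+\eps\sum_{n=1}^N\big(\xi_ng_{n\eps}(u_n)-\sigma(g_{n\eps})\big)\Big\|_{L^2(\Pb)}\le C\eps^{1/2+\gamma}
\end{equation}
and
\begin{equation}\label{eq:mean}
\Big|\E I-\int_{L_T}f\,dx\Big|\le C\eps^{2/(d+1)}.
\end{equation}
As $\eps\to0$, the variables $\eps^{-1/2}(I^{f,T}-\E I^{f,T})$ converge, jointly for any finite set of pairs $(f,T)$, to a centred Gaussian family with covariances
$$
\int_0^{\min\{T,T'\}}\Big(\E\xi_1^2\;\sigma\big(g_t^{f,T}g_t^{f',T'}\big)-\sigma\big(g_t^{f,T}\big)\,\sigma\big(g_t^{f',T'}\big)\Big)\,dt .
$$
\end{theorem}

In other words, the limit is the solution of
$$
\partial_t\vartheta=\dS(A_t\nS\vartheta)+\text{noise},\qquad\vartheta_0=0,
$$
tested against $f\circ y_T$. The noise is white in time, and white in space apart from its constant mode. This is an equation of Edwards--Wilkinson type, whose drift is the linearisation of Firey's flow. For $d=2$, \eqref{eq:mean} allows us to centre at $\int_{L_T}f\,dx$ instead of $\E I$. For $d=3$, the whole difference $I-\int_{L_T}f\,dx$ is $O(\sqrt\eps)$ in $L^2$.

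\subsection{The final shape}

Let $d=3$. We use the following theorem of Andrews \cite{Andrews}. \emph{For every convex body $L_0\subset\R^3$ there is $t_0<|L_0|$ such that $L_t$ is smooth for $t\ge t_0$. As $t\to|L_0|$, the bodies $L_t$ shrink to a point, and after rescaling about this point to a fixed volume they converge to a ball in $C^\infty$.}

We say that $K$ is \emph{$\delta$-round} if it lies between two concentric balls whose radii have ratio $1+\delta$. Let $\Delta$ be the Laplacian of $\Sp$.

\begin{theorem}\label{thm:final}
Let $K_0\subset\R^3$ be any convex body, and let $\xi_n\equiv1$.
\begin{enumerate}
\item[(i)] For every $\delta>0$ there are $V_0,C>0$ such that the following holds for all $\eps>0$ and $M\ge1$. With probability at least $1-C\exp(-\sqrt M/C)$, every $K_n$ with $M\eps\le|K_n|\le V_0$ is $\delta$-round.
\item[(ii)] Place the origin at the point to which the flow shrinks. Let $Y\in C^\infty(\Sp)$ with $\sigma(Y)=0$. For $0<V<|K_0|$, put $N=\lfloor(|K_0|-V)/\eps\rfloor$ and
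$$
Z=\frac1{\sqrt{V\eps}}\Big(\int_{K_N}Y(x/|x|)\,dx-\E\int_{K_N}Y(x/|x|)\,dx\Big).
$$
Then
$$
\lim_{V\to0}\limsup_{\eps\to0}\Big|\E e^{iZ}-\exp\Big(-\tfrac34\big\langle Y,(-\Delta-\tfrac32)^{-1}Y\big\rangle_{L^2(\sigma)}\Big)\Big|=0.
$$
\end{enumerate}
\end{theorem}

Since $Z$ is linear in $Y$, part (ii) describes the late fluctuations of the shape as the Gaussian field with covariance operator $\frac32(-\Delta-\frac32)^{-1}$ on functions of mean zero. A normalised spherical harmonic of degree $j\ge1$ has variance $3/(2j(j+1)-3)$. At high frequencies this field behaves like the Gaussian free field on the sphere, and it does not depend on $K_0$.

\section{The limit shape of the abraded body}\label{sec:limit}

In this section, $c$ and $C$ denote positive constants with the dependence allowed in Theorem~\ref{thm:limit}. We may assume that $\eps$ is small. We write $H_t=h_{L_t}$ also for non-smooth flows.

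\begin{lemma}\label{lem:meanL1}
For every $n\le T/\eps$, we have $\E|K_n\triangle L_{n\eps}|\le C\eps^{1/(2d)}$.
\end{lemma}

\begin{proof}
Since $|K_n|=(|K_0|-v_1-\dots-v_n)_+$, Chebyshev's inequality gives
\begin{equation}\label{eq:volume}
\E\big||K_n|-|L_{n\eps}|\big|\le C\sqrt\eps,\qquad\Pb\big(|K_n|<\tfrac12(|K_0|-T)\big)\le C\eps .
\end{equation}
Let $\delta=\eps^{1/(2d)}$, and let $\zeta$ be an auxiliary uniform point of the ball $B(0,\delta)$. Put
$$
\Gamma(K,L)=\E_\zeta|K\cap(L+\zeta)|=\int_L\Pb_\zeta(x+\zeta\in K)\,dx .
$$
The last integrand is continuous. For convex $K,L\subset K_0$, the quantity $\Gamma(K,L)$ differs from $|K\cap L|$ by at most $C\delta$.

We estimate the decrease of $\Gamma$ in one step. Write $K=K_{n-1}$ and $t=n\eps$, and suppose that $|K|\ge\frac12(|K_0|-T)$. If $s\le t$ and $y_{L_s}(u)+\zeta\in K$, then $H_t(u)+\zeta\cdot u\le h_K(u)$. So by \eqref{eq:flow},
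$$
\Gamma(K,L_{t-\eps})-\Gamma(K,L_t)\le\eps\int_\Sp\Pb_\zeta\big(H_t(u)+\zeta\cdot u\le h_K(u)\big)\,d\sigma(u).
$$
By Lemma~\ref{lem:basic}(ii), every chip has depth at most $\ell=C\eps^{1/d}$. Hence the $n$th chip can meet $L_t+\zeta$ only if $H_t(u_n)+\zeta\cdot u_n\ge h_K(u_n)-\ell$, and so
$$
\E\big[\Gamma(K,L_t)-\Gamma(K_n,L_t)\mid\cF_{n-1}\big]\le\eps\int_\Sp\Pb_\zeta\big(H_t(u)+\zeta\cdot u\ge h_K(u)-\ell\big)\,d\sigma(u).
$$
The two events in these formulas occur together only if $\zeta\cdot u$ lies in a given interval of length $\ell$. This has probability at most $C\ell/\delta\le C\delta$. Thus the total expected decrease is at most $\eps(1+C\delta)$. Without the assumption on $|K|$, it is at most $2\eps$.

Summing over the steps and using \eqref{eq:volume}, we get
$$
\E|K_n\cap L_{n\eps}|\ge|K_0|-n\eps-C\delta=|L_{n\eps}|-C\delta .
$$
The claim follows from \eqref{eq:volume} and $|K\triangle L|=|K|+|L|-2|K\cap L|$.
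\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{lem:basic}(i), changing one pair $(u_j,\xi_j)$ changes $|K_n\triangle L_{n\eps}|$ by at most $2b\eps$. By the bounded differences inequality \cite{McD}, this variable exceeds its mean by more than $\eps^{1/4}$ with probability at most $\exp(-\eps^{-1/2}/(2b^2T))$. Since $\eps^{1/4}\le\eps^{1/(2d)}$, Lemma~\ref{lem:meanL1} and a union bound over $n$ finish the proof.
\end{proof}

\section{The fluctuations of the abraded body}\label{sec:clt}

With Theorem~\ref{thm:final} in mind, we work in a slightly more general setting. Let $K_0$ be any convex body and $0\le t_0<T<T'<|K_0|$, and suppose that $L_t$ is smooth for $t\ge t_0$. We choose the origin in the interior of $L_{T'}$. Fix $f\in C^\infty(\R^d)$, let $g$ solve \eqref{eq:back} on $[t_0,T]$, and put $N=\lfloor T/\eps\rfloor$. The constants $c,C$ may depend on all these data but not on $\eps$, which is assumed to be small.

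The map $(t,u)\mapsto y_t(u)$ is a diffeomorphism from $[t_0,T']\times\Sp$ onto the \emph{shell} $L_{t_0}\setminus\inter L_{T'}$. Hence we can choose $\tau,\psi\in C_c^\infty(\R^d)$ with
$$
\tau(y_t(u))=t\quad(t_0\le t\le T'),\qquad\psi(y_t(u))=g_t(u)\quad(t_0\le t\le T).
$$
Note that $\psi=f$ on $\partial L_T$. For a smooth function $\chi$ on $\R^d$, define the following function on $\Sp$:
$$
\Lambda_t\chi=k_t^{-1}\Big(\partial_t(\chi\circ y_t)+\dS\big(A_t\nS(\chi\circ y_t)\big)\Big).
$$
For $t_0\le t\le T$, we have
\begin{equation}\label{eq:Lambda}
\Lambda_t\psi=0,\qquad\Lambda_t\tau=1/k_t\ge c .
\end{equation}

\subsection{The geometry of a chip}

In this subsection and below, a function of $u\in\Sp$ is extended $1$-homogeneously to $\R^d\setminus\{0\}$ before its Euclidean gradient is taken. The first lemma is Dupin's theorem.

\begin{lemma}\label{lem:dupin}
For $0<v<|K|$, the function $a_K(\cdot,v)$ is $C^1$, and its gradient at $u$ is the centroid of $F_K(u,v)$.
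\end{lemma}

\begin{proof}
The cutting hyperplane meets the interior of $K$. Hence the function $(p,a)\mapsto|K\cap\{x\cdot p\ge a\}|$ is $C^1$ near $(u,a_K(u,v))$. At this point, its derivative in $a$ is minus the area of $F=F_K(u,v)$, and its gradient in $p$ is the integral of $x$ over $F$. Apply the implicit function theorem.
\end{proof}

\begin{lemma}\label{lem:parts}
For every Lipschitz function $w$ on $\Sp$, every smooth $\chi$ and $t\in[t_0,T]$,
$$
\int_\Sp\nabla w\,d\sigma=d\int_\Sp w(u)\,u\,d\sigma(u),\qquad
\int_\Sp\nabla\chi(y_t)\cdot\nabla w\,d\sigma=-\int_\Sp w\,\Lambda_t\chi\,d\sigma .
$$
\end{lemma}

\begin{proof}
We have $\nabla w=\nS w+wu$. So, for a smooth $\Theta\colon\Sp\to\R^d$ with tangential part $\Theta^\top$,
$$
\int_\Sp\Theta\cdot\nabla w\,d\sigma=-\int_\Sp w\,\big(\dS\Theta^\top-\Theta\cdot u\big)\,d\sigma .
$$
If $\Theta$ is constant, then $\dS\Theta^\top=-(d-1)\Theta\cdot u$, which gives the first identity. Now let $\Theta=\nabla\chi(y_t)$. Then $\nS(\chi\circ y_t)=R_t\Theta^\top$ and $\partial_ty_t=-\nS k_t-k_tu$. Therefore
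$$
k_t\Lambda_t\chi=-\Theta^\top\cdot\nS k_t-k_t\Theta\cdot u+\dS(k_t\Theta^\top)=k_t\big(\dS\Theta^\top-\Theta\cdot u\big).\qedhere
$$
\end{proof}

For $j\in\{1,2,3\}$, we say that a convex body $K\subset K_0$ is \emph{$j$-close at step $n$} if $|K\triangle L_{n\eps}|\le j\eps^{1/(3d)}$. By Theorem~\ref{thm:limit}, with probability at least $1-\eps$, the body $K_n$ is $1$-close at step $n$ for every $n\le N$. Put $\eta=\eps^{1/(6d^2)}$, so that $\eta\sqrt{\log(1/\eps)}\le\eps^\gamma$.

\begin{lemma}\label{lem:local}
Let $K$ be $3$-close at step $n$, where $t=n\eps\in[t_0,T]$. Then $d_H(K,L_t)\le C\eta^2$, and for all $u\in\Sp$ and $0<v\le b\eps$
$$
Q_K(u,v)\subset B(y_t(u),C\eta),\qquad B(0,c)\subset\cC_{u,v}(K).
$$
In particular, every point of $\partial K$ is within $C\eta$ of $\partial L_t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(ii), both $d_H(K,L_t)$ and the depth of the chip are at most $C\eta^2$. Since $L_t\supset L_{T'}$, this gives the second inclusion. It also shows that every point of the chip is within $C\eta^2$ of some $x\in L_t$ with $H_t(u)-x\cdot u\le C\eta^2$. The radii of curvature of $L_t$ are bounded, so $L_t$ lies in a ball of bounded radius that touches it at $y_t(u)$. Thus $|x-y_t(u)|^2\le C\eta^2$. Finally, every point of $\partial K$ belongs to some chip.
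\end{proof}

\subsection{The propagation of a defect}

Let $\lambda_F$ denote the uniform probability measure on a face $F$.

\begin{definition}[marked body]
A \emph{marked body} is a pair $(K,\phi)$, where $\phi$ is a probability measure on $\partial K$ that is absolutely continuous with respect to surface area. Chipping with parameters $(u,v)$ takes it to $(\cC_{u,v}(K),\phi')$, where
$$
\phi'=\phi|_{\{x\cdot u\le a\}}+\phi(\{x\cdot u>a\})\,\lambda_F,\qquad a=a_K(u,v),\quad F=F_K(u,v).
$$
If the chipped body is empty, we put $\phi'=0$.
\end{definition}

So the part of the mark that is chipped off is spread uniformly over the new face. The next lemma shows that marks describe the influence of a single chip on the later shape.

\begin{lemma}\label{lem:deriv}
Fix $K$, $u$ and $0<v<|K|$. For $0\le\theta\le v$, let $J_0^\theta=\cC_{u,\theta}(K)$, and for $\theta>0$ let $\phi_0^\theta=\lambda_{F_K(u,\theta)}$. Apply a fixed sequence of further chippings, and let $(J_j^\theta,\phi_j^\theta)$ be the result of the first $j$ of them. Then
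$$
\int_{J_j^0}f\,dx-\int_{J_j^v}f\,dx=\int_0^v\phi_j^\theta(f)\,d\theta .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(i), the sets $J_j^\theta$ decrease in $\theta$, and $\theta\mapsto\int_{J_j^\theta}f\,dx$ is Lipschitz. So it suffices to prove the following for each $\theta\in(0,v)$: as $s\downarrow0$, Lebesgue measure on $J_j^\theta\setminus J_j^{\theta+s}$, divided by $s$, converges weakly to $\phi_j^\theta$. For $j=0$ this set is a thin slab next to $F_K(u,\theta)$, and the claim is clear.

Assume the claim for $j$. Write $J=J_j^\theta$, $\tilde J=J_j^{\theta+s}$ and $\phi=\phi_j^\theta$, and let $\cC$ be the next chipping, with direction $e$. If $\cC(J)$ is empty, there is nothing to prove. Otherwise $\tilde J\to J$ in the Hausdorff metric, and the levels of the two cuts satisfy $\tilde a\le a$ and $\tilde a\to a$. For small $s$, the set $\cC(J)\setminus\cC(\tilde J)$ has volume $s$. It is the disjoint union of
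$$
(J\setminus\tilde J)\cap\{x\cdot e\le a\}\qquad\text{and}\qquad\tilde J\cap\{\tilde a<x\cdot e\le a\}.
$$
The hyperplane $\{x\cdot e=a\}$ meets the interior of $J$, so it is a null set for $\phi$. Hence the first set contributes $\phi|_{\{x\cdot e\le a\}}$ to the limit. Consequently, the second set has volume $s\,\phi(\{x\cdot e>a\})+o(s)$. Its sections orthogonal to $e$ converge uniformly to the new face $F$ of $\cC(J)$, so it contributes $\phi(\{x\cdot e>a\})\lambda_F$.
\end{proof}

If $0\in\inter K$, let $\mu_K$ be the \emph{cone measure} on $\partial K$, that is, $\mu_K(E)=|\{sx:x\in E,\ 0\le s\le1\}|$. For a mark with bounded density, define
$$
\Ent(K,\phi)=\int\log\frac{d\phi}{d\mu_K}\,d\phi .
$$
By Jensen's inequality, $\Ent(K,\phi)\ge-\log|K|$.

Suppose that $B(0,c)\subset K'=\cC_{u,v}(K)$ and $K\subset K_0$. The measures $\mu_K$ and $\mu_{K'}$ agree on the common part of the two boundaries, and $\mu_{K'}|_F=\mu_{K'}(F)\lambda_F$. The chip lies in a bounded dilate of the cone over $F$, so $\mu_{K'}(F)\ge cv$. Therefore
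\begin{equation}\label{eq:density}
\frac{d\lambda_F}{d\mu_{K'}}\le\frac Cv .
\end{equation}

We attach three numbers to the chipping of $(K,\phi)$. Let $\Sigma=\partial K\cap\{x\cdot u>a\}$ and $p=\phi(\Sigma)$. The central projection $\pi(x)=ax/(x\cdot u)$ maps $\Sigma$ bijectively onto the relative interior of $F$. If $p>0$, let $\tilde\phi=p^{-1}\pi_*(\phi|_\Sigma)$. With $w(x,u)=(x\cdot u-a_K(u,v))_+$, put
$$
W=\int w(x,u)\,d\phi(x),\qquad S=p\,(\diam F)^2,\qquad D=p\int\log\frac{d\tilde\phi}{d\lambda_F}\,d\tilde\phi,
$$
where $D=0$ if $p=0$. All three are non-negative. They measure how deep the mark is pushed, how far it is spread, and how much entropy it loses. For fixed $v$, we regard them and the new mark $\phi'$ as functions of $u$.

\begin{lemma}\label{lem:onestep}
Let $K$ be $3$-close at step $n$, where $t=n\eps\in[t_0,T]$. Let $\phi$ be a mark with bounded density, and let $0<v\le b\eps$. Then, with $q(x)=|x|^2$,
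\begin{gather}
\Ent(K',\phi')-\Ent(K,\phi)\le-D+CW\quad\text{for every }u,\label{eq:one1}\\
\int_\Sp\big(\phi'(q)-\phi(q)\big)\,d\sigma\ge\int_\Sp(cS-CW)\,d\sigma .\label{eq:one2}
\end{gather}
Moreover, for every smooth $\chi$, with $C$ depending also on $\chi$,
\begin{equation}\label{eq:one3}
\Big|\int_\Sp\big(\phi'(\chi)-\phi(\chi)-W\Lambda_t\chi\big)\,d\sigma\Big|\le C\eta\int_\Sp\big(W+\sqrt{SD}\big)\,d\sigma .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, $a\ge c$. For $x\in\Sigma$ we have $x=(1+w/a)\pi(x)$. Hence $|x-\pi(x)|\le Cw$, and $\pi_*(\mu_K|_\Sigma)$ has density $(1+w/a)^d$ with respect to $\mu_{K'}$ at the point $\pi(x)$. If $p>0$, it follows that
$$
\frac{d\tilde\phi}{d\lambda_F}(\pi(x))=\frac{d\phi}{d\mu_K}(x)\,\Big(1+\frac wa\Big)^d\,\frac{\mu_{K'}(F)}p .
$$
The density of $\phi'$ on $F$ is $p/\mu_{K'}(F)$. Taking logarithms and integrating over $\Sigma$ against $\phi$, we obtain
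$$
\Ent(K',\phi')-\Ent(K,\phi)=-D+d\int\log(1+w/a)\,d\phi .
$$
This identity is trivial if $p=0$, and it implies \eqref{eq:one1}.

Let $z(u)$ be the centroid of $F$. By Lemma~\ref{lem:dupin}, for each $x\in\partial K$ the function $w(x,\cdot)$ is Lipschitz, and for almost every $u$
\begin{equation}\label{eq:gradient}
\big(z(u)-x\big)\mathbf 1_{\{w(x,u)>0\}}=-\nabla_uw(x,u).
\end{equation}
This is the key identity. For every function $\chi$ we have
$$
\phi'(\chi)-\phi(\chi)=\int_\Sigma\big(\lambda_F(\chi)-\chi(x)\big)\,d\phi(x).
$$

For $\chi=q$, the integrand equals $2x\cdot(z(u)-x)+\lambda_F(|\cdot-x|^2)$. By \eqref{eq:gradient} and Lemma~\ref{lem:parts}, the first term contributes
$$
-2d\iint w(x,u)\,x\cdot u\,d\phi\,d\sigma\ge-C\int W\,d\sigma .
$$
For the second term, shrink $F$ by the factor $1/4$ towards each endpoint of a diameter. The two copies have $\lambda_F$-measure $4^{1-d}$ each, and their distance is at least $\frac12\diam F$. So one of them is at distance at least $\frac14\diam F$ from $x$, and $\lambda_F(|\cdot-x|^2)\ge c(\diam F)^2$. This proves \eqref{eq:one2}.

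For a general $\chi$, write $\chi(x)=\nabla\chi(y_t(u))\cdot x+\chi_u(x)$. By \eqref{eq:gradient} and Lemma~\ref{lem:parts}, the linear part contributes exactly
$$
-\iint\nabla\chi(y_t(u))\cdot\nabla_uw(x,u)\,d\sigma(u)\,d\phi(x)=\int_\Sp W\Lambda_t\chi\,d\sigma .
$$
By Lemma~\ref{lem:local}, the function $\chi_u$ is $C\eta$-Lipschitz on the chip. Replacing $x$ by $\pi(x)$ and using Pinsker's inequality, we get
$$
\Big|\int_\Sigma\big(\lambda_F(\chi_u)-\chi_u(x)\big)\,d\phi(x)\Big|\le C\eta W+p\,\big|\lambda_F(\chi_u)-\tilde\phi(\chi_u)\big|\le C\eta\big(W+\sqrt{SD}\big).
$$
This proves \eqref{eq:one3}.
\end{proof}

We can now show that a mark follows the linearised flow, whatever the small-scale structure of the body on which it starts.

\begin{prop}\label{prop:mark}
Let $t_0/\eps\le m\le N$. Let $(J_m,\phi_m)$ be a deterministic marked body such that $J_m$ is $2$-close at step $m$ and $d\phi_m/d\mu_{J_m}\le\eps^{-3}$. Let $(J_n,\phi_n)$, $m<n\le N$, be obtained from it by the random chippings $(u_n,v_n)$. Then
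$$
\big|\E\phi_N(f)-\phi_m(\psi)\big|\le C\eps^\gamma .
$$
\end{prop}

\begin{proof}
Apply the same chippings to $L_{m\eps}$. By Theorem~\ref{thm:limit} and Lemma~\ref{lem:basic}(i), with probability at least $1-\eps$ every $J_n$ is $3$-close at step $n$. Let $\nu$ be the first $n\ge m$ for which this fails or $n=N$. Let $W_n,S_n,D_n$ be the numbers attached to the $n$th chipping, and put
$$
\mathsf W=\E\sum_{m<n\le\nu}W_n,\qquad\mathsf S=\E\sum_{m<n\le\nu}S_n,\qquad\mathsf D=\E\sum_{m<n\le\nu}D_n .
$$
Clearly $\mathsf W<\infty$. Given $\cF_{n-1}$ and $\xi_n$, the direction $u_n$ has law $\sigma$. So we can sum the estimates of Lemma~\ref{lem:onestep} up to the stopping time $\nu$. The initial entropy is at most $3\log(1/\eps)$, and the final one is at least $-\log|K_0|$. Thus \eqref{eq:one1} and \eqref{eq:one2} give
$$
\mathsf D\le C\log(1/\eps)+C\mathsf W,\qquad\mathsf S\le C+C\mathsf W .
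$$
By \eqref{eq:one3} and the Cauchy--Schwarz inequality, for $\chi\in\{\tau,\psi\}$,
\begin{align*}
\Big|\E\phi_\nu(\chi)-\phi_m(\chi)-\E\sum_{m<n\le\nu}W_n\,\Lambda_{(n-1)\eps}\chi(u_n)\Big|
&\le C\eta\big(\mathsf W+\sqrt{\mathsf S\mathsf D}\big)\\
&\le C\eps^\gamma(1+\mathsf W).
\end{align*}
First take $\chi=\tau$. By \eqref{eq:Lambda}, we obtain $c\mathsf W\le C+C\eps^\gamma(1+\mathsf W)$, and so $\mathsf W\le C$. Then take $\chi=\psi$. The sum vanishes, so $|\E\phi_\nu(\psi)-\phi_m(\psi)|\le C\eps^\gamma$.

Outside an event of probability $\eps$, we have $\nu=N$, and by Lemma~\ref{lem:local} the measure $\phi_N$ is carried by the $C\eta$-neighbourhood of $\partial L_T$. In this neighbourhood $|f-\psi|\le C\eta$, and the claim follows.
\end{proof}

\subsection{The influence of a collision}

Let $I=\int_{K_N}f\,dx$. Let $U_n(K)$ be the expected integral of $f$ over the body obtained from $K$ by the chippings with indices $n+1,\ldots,N$. Put $X_n=U_n(K_{n-1})-U_n(K_n)$. Since $\E[I\mid\cF_n]=U_n(K_n)$ and $U_n(K_{n-1})$ is $\cF_{n-1}$-measurable,
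\begin{equation}\label{eq:mart}
I-\E I=-\sum_{n=1}^N\big(X_n-\E[X_n\mid\cF_{n-1}]\big).
\end{equation}
By Lemma~\ref{lem:basic}(i), $|X_n|\le C\eps$. Let $m_0=\lceil t_0/\eps\rceil$.

\begin{lemma}\label{lem:influence}
For $m_0<n\le N$,
$$
\|X_n-v_ng_{n\eps}(u_n)\|_{L^2(\Pb)}\le C\eps^{1+\gamma}.
$$
If $\xi_j\equiv1$, then for $1\le n\le m_0$,
$$
\|X_n-\eps\sigma(g_T)\|_{L^2(\Pb)}\le\eps\|g_{t_0}-\sigma(g_T)\|_\infty+C\eps^{1+\gamma}.
$$
\end{lemma}

\begin{proof}
Suppose that $|K_{n-1}|>v_n$, and let $0<\theta\le v_n$. At step $n$, start from the body $\cC_{u_n,\theta}(K_{n-1})$ with the uniform mark on its new face. Let $(K_j^\theta,\phi_j^\theta)$, $j\ge n$, be its evolution under the later chippings. By Lemma~\ref{lem:deriv},
$$
X_n=\int_0^{v_n}\E\big[\phi_N^\theta(f)\mid\cF_n\big]\,d\theta .
$$
The values $\theta<\eps^2$ contribute $O(\eps^2)$, so we consider only $\theta\ge\eps^2$. An event of probability at most $\eps$ contributes $O(\eps^{3/2})$ to the norms in the statement, and may also be ignored.

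Let $n>m_0$, and assume that $K_{n-1}$ is $1$-close at step $n-1$. Then $K_n^\theta$ is $2$-close at step $n$. By \eqref{eq:density}, its mark has density at most $C\eps^{-2}$. Proposition~\ref{prop:mark} and Lemma~\ref{lem:local} give
$$
\E\big[\phi_N^\theta(f)\mid\cF_n\big]=\phi_n^\theta(\psi)+O(\eps^\gamma)=g_{n\eps}(u_n)+O(\eps^\gamma).
$$
This proves the first claim.

Now let $\xi_j\equiv1$ and $n\le m_0$, and assume that $K_{m_0}$ is $1$-close at step $m_0$. Then $K_{m_0}^\theta$ is $2$-close, and every $K_j^\theta$ with $j\le m_0$ contains $K_{m_0}\supset B(0,c)$. A chipping leaves the density of the mark unchanged on the old part of the boundary. So by \eqref{eq:density}, the density of $\phi_{m_0}^\theta$ is at most $C\eps^{-2}$. This mark is carried by the $C\eta$-neighbourhood of $\partial L_{t_0}$. Hence Proposition~\ref{prop:mark} gives
$$
\big|\E[\phi_N^\theta(f)\mid\cF_{m_0}]-\sigma(g_T)\big|\le\|g_{t_0}-\sigma(g_T)\|_\infty+C\eps^\gamma .
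$$
The second claim follows, because conditioning on $\cF_n$ does not increase the $L^2$ norm.
\end{proof}

\subsection{The mean}

For a convex body $K$, let $K^*=\bigcap_{u\in\Sp}\cC_{u,b\eps}(K)$ be its floating body. We use the bound of B\'ar\'any and Larman \cite{BL}: if $b\eps/|K|$ is small enough, then
\begin{equation}\label{eq:BL}
|K\setminus K^*|\le C_d\,|K|\,\big(b\eps/|K|\big)^{2/(d+1)},
\end{equation}
where $C_d$ depends only on the dimension.

\begin{lemma}\label{lem:mean}
If $t_0=0$, then $|\E I-\int_{L_T}f\,dx|\le C\eps^{2/(d+1)}$.
\end{lemma}

\begin{proof}
For a smooth $\chi$, put $\beta(\chi)=\E\int_{K_N}\chi\,dx-\int_{L_{N\eps}}\chi\,dx$. In the $n$th term of the sums below, $t=(n-1)\eps$, $Q_n$ is the $n$th chip, $Y_n=y_t(u_n)$, and $\E_n$ is the expectation restricted to the event that $K_{n-1}$ is $1$-close at step $n-1$. By \eqref{eq:flow},
$$
\beta(\chi)=-\sum_{n=1}^N\E_n\int_{Q_n}\big(\chi(x)-\chi(Y_n)\big)\,dx+O(\eps).
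$$
Write $\chi(x)-\chi(Y_n)=\nabla\chi(Y_n)\cdot(x-Y_n)+r_n(x)$. Slicing the chip and using Lemma~\ref{lem:dupin}, we get
$$
\int_{Q_n}(x-Y_n)\,dx=\int_0^{v_n}\nabla\big(a_{K_{n-1}}(\cdot,\theta)-H_t\big)(u_n)\,d\theta .
$$
So, by Lemma~\ref{lem:parts},
\begin{equation}\label{eq:beta}
\begin{split}
\beta(\chi)={}&\sum_{n=1}^N\E_n\int_0^{v_n}\!\!\int_\Sp\big(a_{K_{n-1}}(\cdot,\theta)-H_t\big)\Lambda_t\chi\,d\sigma\,d\theta\\
&-\sum_{n=1}^N\E_n\int_{Q_n}r_n\,dx+O(\eps).
\end{split}
\end{equation}
Let $G=\sum_n\E_n\int_{Q_n}|x-Y_n|^2\,dx$. Since $\Lambda_t\psi=0$, we have $|\beta(\psi)|\le C(G+\eps)$.

To bound $G$, we take $\chi=e^{-\alpha N\eps}-e^{-\alpha\tau}$ with a large constant $\alpha$. The Hessian of $\tau$ is negative definite on the tangent spaces of its level sets in the shell. Hence the Hessian of $\chi$ is negative definite in a neighbourhood of the shell, once $\alpha$ is large. By Lemma~\ref{lem:local}, $r_n(x)\le-c|x-Y_n|^2$ on $Q_n$. Moreover, $\Lambda_t\chi=\alpha e^{-\alpha t}/k_t$, and $k_t^{-1}d\sigma$ is the surface area measure of $L_t$.

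Write $K=K_{n-1}$. For $\theta\le b\eps$ we have $a_K(\cdot,\theta)\ge h_{K^*}$. Minkowski's first inequality \cite{Sch} and \eqref{eq:BL} give
\begin{align*}
\int_\Sp\big(a_K(\cdot,\theta)-H_t\big)k_t^{-1}\,d\sigma&\ge d\,|K^*|^{1/d}|L_t|^{1-1/d}-d\,|L_t|\\
&\ge\big(|K|-|L_t|\big)-C\big(|K|-|L_t|\big)^2-C\eps^{2/(d+1)}.
\end{align*}
If $K$ is non-empty, then $|K|-|L_t|=\eps\sum_{j<n}(1-\xi_j)$. This sum is bounded, centred and independent of $v_n$, and its variance is $O(\eps)$. So \eqref{eq:beta} yields
$$
\beta(\chi)\ge cG-C\eps^{2/(d+1)}.
$$

On the other hand, if $K_N$ is $1$-close at step $N$, then $K_N\triangle L_{N\eps}$ lies in the shell. There $\chi$ is non-negative inside $L_{N\eps}$ and negative outside. Let $P$ be the expectation of $\int_{K_N\triangle L_{N\eps}}|\chi|\,dx$ restricted to this event. Then $\beta(\chi)=-P+O(\eps)$, and therefore
$$
G+P\le C\eps^{2/(d+1)}.
$$
Finally, $f-\psi$ vanishes on $\partial L_T$, so $|f-\psi|\le C(|\chi|+\eps)$ on the shell. Thus
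$$
|\beta(f)|\le|\beta(\psi)|+C(P+\eps)\le C\eps^{2/(d+1)}.
$$
Replacing $L_{N\eps}$ by $L_T$ costs $O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Take $t_0=0$. By \eqref{eq:mart}, the random variable inside the norm in \eqref{eq:linear} is a sum of $N$ martingale differences. By Lemma~\ref{lem:influence}, each has $L^2$ norm at most $C\eps^{1+\gamma}$. They are orthogonal, so \eqref{eq:linear} follows. The bound \eqref{eq:mean} is Lemma~\ref{lem:mean}. The terms of the sum in \eqref{eq:linear} are independent, centred and uniformly bounded. Lindeberg's theorem gives the joint convergence, and the covariances are the limits of the corresponding Riemann sums.
\end{proof}

\section{The final shape of the abraded body with equal chips}\label{sec:final}

In this section $d=3$ and $\xi_n\equiv1$, so $|K_n|=|K_0|-n\eps$ until the body is used up.

\subsection{Roundness}

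We measure the distance from a ball by the entropy of Firey \cite{Firey} and of Guan and Ni \cite{GN},
$$
\cE(K)=\sup_{z\in\inter K}\int_\Sp\log\big(h_K(u)-z\cdot u\big)\,d\sigma(u)-\frac13\log\frac{|K|}{|B(0,1)|}.
$$
It is invariant under translations and dilations. By \cite[Section~2]{GN}, $\cE\ge0$ with equality only for balls, and the diameter of a body of unit volume is bounded in terms of $\cE$. The supremum is monotone under inclusion, and it changes by $\log s$ under a dilation by $s$. Hence $\cE$ is continuous in the Hausdorff metric. It follows that, for $\beta>0$, the family $\mathcal K_\beta$ of bodies with unit volume, centroid $0$ and $\cE\le\beta$ is compact.

We recall why $\cE(L_t)$ is non-increasing. By approximation, we may assume that the flow is smooth. Fix a time and an interior point $z$ of the body at that time, and take $z$ as the origin. At all earlier times, Jensen's inequality gives
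$$
\frac d{dt}\int_\Sp\log H_t\,d\sigma=-\int_\Sp\frac{k_t}{H_t}\,d\sigma\le-\Big(\int_\Sp\frac{H_t}{k_t}\,d\sigma\Big)^{-1}=-\frac1{3|L_t|}=\frac13\,\frac d{dt}\log|L_t| .
$$
Integrating and taking the supremum over $z$ gives the monotonicity. By Andrews' theorem, $\cE(L_t)\to0$ as $t\to|L_0|$.

\begin{lemma}\label{lem:stage}
For every $\beta>0$ there are $T\in(0,1)$ and $C,\eps_0>0$ with the following property. If $K_0\in\mathcal K_\beta$ and $\eps\le\eps_0$, then with probability at least $1-C\exp(-\eps^{-1/2}/C)$
$$
\cE(K_n)\le2\beta\ \text{ for all }n\le T/\eps,\qquad\text{and}\qquad\cE(K_{\lfloor T/\eps\rfloor})\le\beta .
$$
\end{lemma}

\begin{proof}
By \eqref{eq:flowcontr} and Lemma~\ref{lem:basic}(ii), for each $t<1$ the function $K_0\mapsto\cE(L_t)$ is continuous on $\mathcal K_\beta$. These functions decrease to zero as $t\to1$. By Dini's theorem, there is $T<1$ such that $\cE(L_T)\le\beta/2$ for every $K_0\in\mathcal K_\beta$. The constant in Theorem~\ref{thm:limit} is uniform on $\mathcal K_\beta$. Also, $\cE$ is uniformly continuous on the convex bodies of volume at least $1-T$ in a fixed ball. The claim follows.
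\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:final}(i)]
By compactness, we can choose $\beta>0$ such that every body with $\cE\le2\beta$ is $\delta$-round. Let $T$ and $\eps_0\le T/2$ be as in Lemma~\ref{lem:stage}. Choose $t_1>0$ with $\cE(L_{t_1})\le\beta/2$, and put $V_0=|K_0|-t_1$. We may assume that $M$ is large, since otherwise the claim holds for a large enough $C$. We may also assume that $M\eps\le V_0$, since otherwise there is nothing to prove.

Let $n_1=\lfloor t_1/\eps\rfloor$. By Theorem~\ref{thm:limit}, $\cE(K_{n_1})\le\beta$ outside an event of probability at most $C\exp(-\sqrt M/C)$. Define recursively $V_j=|K_0|-n_j\eps$ and $n_{j+1}=n_j+\lfloor TV_j/\eps\rfloor$, as long as $V_j\ge M\eps$. Then $V_{j+1}\le(1-T/2)V_j$.

Suppose that $\cE(K_{n_j})\le\beta$. After a translation and a dilation, the process from step $n_j$ onwards is a random chipping sequence started in $\mathcal K_\beta$, with chip volume $\eps/V_j\le1/M$. By Lemma~\ref{lem:stage}, all the bodies up to step $n_{j+1}$ are $\delta$-round and $\cE(K_{n_{j+1}})\le\beta$, except with conditional probability at most $C\exp(-\sqrt{V_j/\eps}/C)$. The numbers $V_j/\eps$ are at least $M$ and decrease at least geometrically. So the sum of these probabilities is at most $C'\exp(-\sqrt M/C')$.
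\end{proof}

\subsection{The limiting field}

\begin{proof}[Proof of Theorem~\ref{thm:final}(ii)]
Fix $t_0$ as in Andrews' theorem. Let $V$ be small and $T=|K_0|-V$. Choose a smooth $f$ which equals $Y(x/|x|)$ outside a closed ball about the origin contained in $\inter L_T$. By Theorem~\ref{thm:limit}, the body $K_N$ contains this ball except with probability $o(\eps)$. Thus $Z$ differs from $(V\eps)^{-1/2}(I-\E I)$ by a variable that tends to zero in $L^2$ as $\eps\to0$.

Let $g$ solve \eqref{eq:back} on $[t_0,T]$, and put $\tilde g_t=g_t-\sigma(g_T)$, which has mean zero. By \eqref{eq:mart} and Lemma~\ref{lem:influence}, $Z=Z'+Z''$, where
$$
Z'=-\sqrt{\eps/V}\sum_{m_0<n\le N}\tilde g_{n\eps}(u_n),\qquad\limsup_{\eps\to0}\E(Z'')^2\le\frac{t_0}V\,\|\tilde g_{t_0}\|_\infty^2 .
$$
As $\eps\to0$, the variable $Z'$ converges in law to a centred Gaussian with variance
$$
\mathsf v(V)=\frac1V\int_{t_0}^T\|\tilde g_t\|_2^2\,dt,
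$$
where $\|\cdot\|_2$ is the norm of $L^2(\sigma)$. It remains to show that, as $V\to0$,
\begin{equation}\label{eq:goal}
\|\tilde g_{t_0}\|_\infty=o(\sqrt V),\qquad\mathsf v(V)\to\tfrac32\big\langle Y,(-\Delta-\tfrac32)^{-1}Y\big\rangle_{L^2(\sigma)}.
\end{equation}
In the rest of the proof, the constants do not depend on $V$.

Put $s=\frac13\log(|L_t|/V)$ and $G_s=\tilde g_t$, and let $s_0$ be the value of $s$ at $t=t_0$. Then
$$
\partial_sG_s=\dS(B_t\nS G_s),\qquad B_t=3|L_t|A_t,\qquad\mathsf v(V)=\int_0^{s_0}3e^{3s}\|G_s\|_2^2\,ds .
$$
The matrix $B_t$ is unchanged by dilations of $L_t$, and it is the identity for a ball. By Andrews' theorem, $B_t\to\mathrm{Id}$ uniformly as $t\to|K_0|$, and $G_0\to Y$ uniformly as $V\to0$.

Fix $t_1>t_0$ such that $B_t\ge0.9\,\mathrm{Id}$ for $t\ge t_1$. The first non-zero eigenvalue of $-\Delta$ is $2$, so $\frac d{ds}\|G_s\|_2^2\le-3.6\,\|G_s\|_2^2$ as long as $t\ge t_1$. The remaining interval of $s$ has a fixed length, and $\|G_s\|_2$ does not increase on it. Hence
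\begin{equation}\label{eq:decay}
\|G_s\|_2^2\le Ce^{-3.6s}\qquad(0\le s\le s_0).
\end{equation}
In particular, $\|\tilde g_{t_1}\|_2\le CV^{0.6}$. On $[t_0,t_1]$, equation \eqref{eq:back} is uniformly parabolic with smooth coefficients that do not depend on $V$. So $\|\tilde g_{t_0}\|_\infty\le C\|\tilde g_{t_1}\|_2\le CV^{0.6}$. This is the first part of \eqref{eq:goal}.

Let $\bar G_s=e^{s\Delta}Y$. For $t\ge t_1$, the energy estimate for the difference reads
$$
\frac d{ds}\|G_s-\bar G_s\|_2^2\le C\,\|B_t-\mathrm{Id}\|_\infty^2\,\|\nS\bar G_s\|_2^2 .
$$
Thus $G_s\to\bar G_s$ in $L^2(\sigma)$ for each fixed $s$, as $V\to0$. By \eqref{eq:decay} and dominated convergence,
$$
\mathsf v(V)\to\int_0^\infty3e^{3s}\|e^{s\Delta}Y\|_2^2\,ds=3\big\langle Y,(-2\Delta-3)^{-1}Y\big\rangle_{L^2(\sigma)}.
$$
This is the second part of \eqref{eq:goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andrews} B.~Andrews. Gauss curvature flow: the fate of the rolling stones. \emph{Invent. Math.}, 138:151--161, 1999.

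\bibitem{BDS} B.~B\'ar\'any, G.~Domokos, and \'A.~Szesztay. On an abrasion motivated fractal model. arXiv:2402.17765, 2024.

\bibitem{BL} I.~B\'ar\'any and D.~G. Larman. Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika}, 35:274--291, 1988.

\bibitem{Bloore} F.~J. Bloore. The shape of pebbles. \emph{Math. Geol.}, 9:113--122, 1977.

\bibitem{BCD} S.~Brendle, K.~Choi, and P.~Daskalopoulos. Asymptotic behavior of flows by powers of the Gaussian curvature. \emph{Acta Math.}, 219:1--16, 2017.

\bibitem{CS} J.~Calder and C.~K. Smart. The limit shape of convex hull peeling. \emph{Duke Math. J.}, 169:2079--2124, 2020.

\bibitem{CT} M.~G. Crandall and L.~Tartar. Some relations between nonexpansive and order preserving mappings. \emph{Proc. Amer. Math. Soc.}, 78:385--390, 1980.

\bibitem{DJST} G.~Domokos, D.~J. Jerolmack, A.~\'A. Sipos, and \'A.~T\"or\"ok. How river rocks round: resolving the shape-size paradox. \emph{PLoS ONE}, 9(2):e88657, 2014.

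\bibitem{DSV} G.~Domokos, A.~\'A. Sipos, and P.~V\'arkonyi. Continuous and discrete models for abrasion processes. \emph{Period. Polytech. Archit.}, 40:3--8, 2009.

\bibitem{FF} P.~A. Ferrari and L.~R.~G. Fontes. Current fluctuations for the asymmetric simple exclusion process. \emph{Ann. Probab.}, 22:820--832, 1994.

\bibitem{Firey} W.~J. Firey. Shapes of worn stones. \emph{Mathematika}, 21:1--11, 1974.

\bibitem{GH} M.~Gage and R.~S. Hamilton. The heat equation shrinking convex plane curves. \emph{J. Differential Geom.}, 23:69--96, 1986.

\bibitem{GN} P.~Guan and L.~Ni. Entropy and a convergence theorem for Gauss curvature flow in high dimension. \emph{J. Eur. Math. Soc.}, 19:3735--3761, 2017.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{Ham} R.~S. Hamilton. Worn stones with flat sides. In \emph{A tribute to Ilya Bakelman}, Discourses Math. Appl. 3, pages 69--78, 1994.

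\bibitem{IM1} H.~Ishii and T.~Mikami. A two-dimensional random crystalline algorithm for Gauss curvature flow. \emph{Adv. in Appl. Probab.}, 34:491--504, 2002.

\bibitem{IM2} H.~Ishii and T.~Mikami. Convexified Gauss curvature flow of sets: a stochastic approximation. \emph{SIAM J. Math. Anal.}, 36:552--579, 2004.

\bibitem{KR} P.~L. Krapivsky and S.~Redner. Smoothing a rock by chipping. \emph{Phys. Rev. E}, 75:031119, 2007.

\bibitem{Kuz} N.~N. Kuznetsov. Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation. \emph{USSR Comput. Math. Math. Phys.}, 16(6):105--119, 1976.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, London Math. Soc. Lecture Note Ser. 141, pages 148--188, 1989.

\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.}, 183:55--84, 1997.

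\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$. \emph{Comm. Math. Phys.}, 140:417--448, 1991.

\bibitem{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge University Press, 2014.

\bibitem{Tso} K.~Tso. Deforming a hypersurface by its Gauss--Kronecker curvature. \emph{Comm. Pure Appl. Math.}, 38:867--882, 1985.

\bibitem{UY} T.~K. Ushijima and H.~Yagisita. Convergence of a three-dimensional crystalline motion to Gauss curvature flow. \emph{Japan J. Indust. Appl. Math.}, 22:443--459, 2005.

\end{thebibliography}

\end{document}
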